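\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[A Sharkovskii theorem for orientation-reversing homeomorphisms]{A Sharkovskii theorem for orientation-reversing homeomorphisms of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an orientation-reversing homeomorphism of the plane with an orbit of odd period $n\geq 3$ has orbits of all periods $m>n$. The map need not be smooth, dissipative or close to a one-dimensional map, and the orbit is arbitrary. Together with Bonino's theorem on period two, this is the only restriction on the periods, so we obtain the complete list of the sets of periods of plane homeomorphisms.

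On the sphere we determine which prime periods are forced by two coprime odd periods. The result for the plane applies to orientation-reversing embeddings of the disc and to all H\'enon and Lozi maps with negative Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

The periods of a one-dimensional map are governed by the following classical result \cite{Sh}.

\begin{theorem}[Sharkovskii]\label{th:shar}
Arrange the positive integers as
\[
3\triangleleft 5\triangleleft 7\triangleleft\dots\triangleleft 2\cdot3\triangleleft 2\cdot 5\triangleleft\dots\triangleleft 2^2\cdot3\triangleleft 2^2\cdot5\triangleleft\dots\triangleleft 2^3\triangleleft 2^2\triangleleft 2\triangleleft 1 .
\]
Whenever $n$ is a period of a continuous interval map, so is every $m$ with $n\triangleleft m$.
\end{theorem}

We ask how much of this theorem remains true in dimension two. A rotation of the plane shows that some hypothesis is needed, and the usual one is that the map is nearly one-dimensional. Zgliczy\'nski \cite{Z} and Li and Zgliczy\'nski \cite{LZ} treated small multidimensional perturbations of interval maps. Gierzkiewicz and Zgliczy\'nski \cite{GZ} replaced smallness by a condition that can be verified, namely that the given orbit is enclosed in a contracting grid, and their theorem was extended to Banach spaces in \cite{GS}. For mildly dissipative disc diffeomorphisms with zero entropy the sets of periods were described by Crovisier, Pujals and Tresser \cite{CPT}. A second approach puts the hypothesis on the braid traced by the orbit: an orbit of period $3$ of pseudo-Anosov type forces all periods \cite{GST,K,LM}.

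Our main result shows that for a large part of Theorem~\ref{th:shar} it is enough to assume that the map reverses orientation.

\begin{theorem}\label{th:main}
Let $f$ be an orientation-reversing homeomorphism of the plane. If $f$ has an $n$-periodic point for some odd $n\geq3$, then $f$ has an $m$-periodic point for every $m>n$.
\end{theorem}

In particular, the odd periods $3,5,7,\dots$ force one another exactly as they do on the interval.

The closest earlier results are the following. An orientation-reversing homeomorphism of the sphere with two different odd periods has positive entropy. This is due to Blanchard and Franks \cite{BF}, and was extended to other surfaces by Handel \cite{H}. Under the assumptions of Theorem~\ref{th:main}, Nielsen--Thurston theory provides all sufficiently large periods, and the case $n=3$ is in essence contained in the work on period $3$ quoted above. Bonino \cite{Bo} proved that every period greater than $2$ forces period $2$. To our knowledge, the exact set of periods forced by a general odd $n$ has not been determined before. The next theorem shows that Bonino's implication and ours are the only ones.

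\begin{theorem}\label{th:class}
A set $E\subset\N$ is the set of periods of an orientation-reversing homeomorphism of the plane if and only if it satisfies two conditions:
\begin{enumerate}
\item if $E$ contains a number greater than $2$, then $2\in E$;
\item if $E$ contains an odd number $n\geq3$, then it contains every $m>n$.
\end{enumerate}
\end{theorem}

For example, period $5$ forces the periods $2,6,7,8,\dots$, but unlike on the interval it does not force period $4$. The sets of periods of orientation-preserving plane homeomorphisms are the empty set and all sets containing $1$, as one sees from Brouwer's theorem and from examples with concentric invariant circles. Thus Theorem~\ref{th:class} completes the classification for all homeomorphisms of the plane.

A plane homeomorphism is a sphere homeomorphism with a fixed point at infinity. Without assuming a fixed point we prove the following.

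\begin{theorem}\label{th:sphere}
Let $f$ be an orientation-reversing homeomorphism of the sphere.
\begin{enumerate}
\item If $p,q,r\in\N$ are odd and each of $f^p$, $f^q$, $f^r$ has a fixed point, then $f^{p+q+r}$ has a fixed point.
\item If $p\neq q$ are odd periods of $f$, then every prime of the form $ip+jq$ with $i,j\in\N$ is a period of $f$.
\end{enumerate}
Conversely, for all coprime odd $p\neq q$ there is an orientation-reversing homeomorphism of the sphere which has periods $p$ and $q$, and no periods other than $2$, $p$, $q$ and numbers $ip+jq$ with $i,j\in\N$.
\end{theorem}

So two coprime odd periods $p\neq q$ force every prime period above $pq$. The half-line in Theorem~\ref{th:main} and the combinations in Theorem~\ref{th:sphere} are familiar from the theorems of Block \cite{Bl} and Bernhardt \cite{Be} on circle maps, and our examples are built from circle maps.

The geometry behind the proofs is as follows. Suppose that two points are fixed by an odd iterate of $f$. This iterate acts on the circle of directions of chords like a reflection, and a reflection of a circle has two fixed points. As a result, the winding of one point about the other leaves only a two-valued invariant, which we read as `to the left' or `to the right'. This relation need not be transitive, but it has an intermediate value property: an iterate without fixed points moves all points of odd period to the same side. This property takes over the role played by covering relations in \cite{Z,GZ}. We use it on the universal cover of the complement of a suitable $2$-periodic orbit, where least periods are easy to recognize.

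The paper is organized as follows. Section~\ref{sec:tools} states three known theorems which we need. In Section~\ref{sec:sign} we define the relative position of two points and prove the intermediate value property. In Section~\ref{sec:unroll} we find the $2$-periodic orbit. The forcing results are proved in Section~\ref{sec:main} and their converses in Section~\ref{sec:models}. Section~\ref{sec:app} contains applications.

\subsection*{Notation:}
\begin{itemize}
\item $\N=\{1,2,\dots\}$. The plane is $\CC$ and the sphere is $S^2=\CC\cup\{\infty\}$.
\item `Period' and `$n$-periodic' always refer to the least period. $\Per(f)$ is the set of periods of $f$ and $\Fix(f)$ is its set of fixed points.
\item $C=\{(x,y)\in\CC^2: x\neq y\}$. The \emph{winding number} of a loop $(x(t),y(t))$ in $C$ is that of $x(t)-y(t)$ about $0$. It identifies $\pi_1(C)$ with $\Z$. For a plane homeomorphism $f$, the map $f\times f$ preserves winding numbers if $f$ preserves orientation, and changes their sign otherwise.
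\end{itemize}

\section{Theorems of Brouwer, Bonino and Le Calvez}\label{sec:tools}

\begin{theorem}[Brouwer \cite{Br}]\label{th:brouwer}
An orientation-preserving homeomorphism of the plane with a periodic point has a fixed point.
\end{theorem}

\begin{theorem}[Bonino \cite{Bo}]\label{th:bonino}
An orientation-reversing homeomorphism of the sphere with a point of period at least $3$ has a $2$-periodic point.
\end{theorem}

Let $g$ be an orientation-preserving homeomorphism of the plane. Choose an isotopy $(g_t)_{t\in[0,1]}$ from the identity to $g$ and extend it by $g_{t+1}=g_t\circ g$. If $x$ is $n$-periodic for $g$, $n\geq2$, and $y\in\Fix(g)$, denote by $\ell(x,y)$ the winding number of the loop
\[
[0,n]\ni t\mapsto (g_t(x),g_t(y)).
\]
Clearly $\ell(g(x),y)=\ell(x,y)$. The residue of $\ell(x,y)$ modulo $n$ does not depend on the isotopy. Indeed, the numbers of turns made by a pair in unit time under two isotopies differ by a continuous integer-valued function on the connected space $C$, that is, by a constant. The class of $\ell(x,y)/n$ in $\R/\Z$ is the rotation number of $x$ in the annulus $\CC\setminus\{y\}$. The following theorem, which answered a question of Franks, says that this class is non-zero for some $y$.

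\begin{theorem}[Le Calvez \cite{LC}]\label{th:lecalvez}
If an orientation-preserving homeomorphism $g$ of the plane has an $n$-periodic point $x$, $n\geq2$, then there is $y\in\Fix(g)$ with $\ell(x,y)\not\equiv0\pmod n$.
\end{theorem}

\section{Relative position of points of odd period}\label{sec:sign}

\subsection{Glides}

\begin{definition}
A \emph{glide} is an orientation-reversing homeomorphism $F$ of $\CC$ such that $F(z+1)=F(z)+1$ for all $z$. For $w=(k,m)\in\Z^2$ we put
\[
F_w(z)=F^m(z)-k .
\]
We call $h(w)=m$ the \emph{height} of $w$, and we call $w$ \emph{odd} or \emph{even} according to the parity of its height. Finally,
\[
\Sigma=\{w\in\Z^2:\Fix(F_w)\neq\varnothing\}.
\]
\end{definition}

The simplest glides are the maps $z\mapsto\bar z+\alpha$ with $\alpha\in\R$. For the rest of this section $F$ is an arbitrary glide. The maps $F_w$ form an action of $\Z^2$, and $F_w$ reverses orientation exactly when $w$ is odd. Every integer multiple of an element of $\Sigma$ belongs to $\Sigma$, and $(k,0)\notin\Sigma$ for $k\neq0$.

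The universal cover of $C$ is
\[
\widetilde C=\{(x,y,\theta)\in C\times\R:\ x-y=|x-y|\,e^{2\pi i\theta}\}.
\]
The exchange of the two points lifts to the map $J(x,y,\theta)=(y,x,\theta+\frac12)$, and $J^2$ generates the group of deck transformations.

\begin{lemma}\label{lem:lift}
There is an action $w\mapsto\widehat F_w$ of $\Z^2$ on $\widetilde C$ such that $\widehat F_w$ is a lift of $F_w\times F_w$ and
\begin{enumerate}
\item $\widehat F_w(x,x-k,0)=(F_w(x),F_w(x)-k,0)$ for all $w\in\Z^2$, $x\in\CC$ and $k\in\N$;
\item $\widehat F_w\circ J=J^{-1}\circ\widehat F_w$ for all odd $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widehat F$ be a lift of $F\times F$. For $k\in\N$ we have
\[
\widehat F(x,x-k,0)=(F(x),F(x)-k,c_k),
\]
where $c_k$ is an integer, independent of $x$ by continuity. Choose the lift so that $c_1=0$.

We claim that $c_k=0$ for all $k$. We use the extreme point trick from Hopf's proof of the Umlaufsatz. The function $\operatorname{Im}F$ is $1$-periodic on $\R$, so it attains its minimum over $\R$ at some $t_0$. Consider the image under $\widehat F$ of the path $(t_0+t,t_0,0)$, $1\leq t\leq k$. Its last coordinate runs from $c_1=0$ to $c_k$. It stays in $[0,\frac12]$, because the vector $F(t_0+t)-F(t_0)$ stays in the closed upper half-plane. Hence $c_k=0$.

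Put $\widehat T(x,y,\theta)=(x+1,y+1,\theta)$. The maps $\widehat F\widehat T$ and $\widehat T\widehat F$ are lifts of the same map and agree at the points $(x,x-1,0)$, so they are equal. Therefore $\widehat F_{(k,m)}=\widehat T^{-k}\widehat F^m$ is an action, and it satisfies (1).

The map $\widehat FJ\widehat F^{-1}$ is a lift of the exchange, so it is a power $J^i$. Since $F\times F$ changes the sign of winding numbers, $\widehat FJ^2\widehat F^{-1}=J^{-2}$, and so $i=-1$. As $\widehat T$ commutes with $J$, we get (2).
\end{proof}

\subsection{The sign of a pair}

\begin{definition}
Let $v\in\Z^2$ be odd and let $x\neq y$ be fixed points of $F_v$. Take $\xi\in\widetilde C$ lying over $(x,y)$. Then $\widehat F_v(\xi)=J^{2c}(\xi)$ for some $c\in\Z$, and we put
\[
\varepsilon_v(x,y)=(-1)^c .
\]
\end{definition}

By Lemma~\ref{lem:lift}(2), for every $i\in\Z$ we have
\begin{equation}\label{eq:shift}
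\widehat F_v(J^i\xi)=J^{2(c-i)}(J^i\xi).
\end{equation}
Taking $i$ even, we see that $\varepsilon_v(x,y)$ does not depend on the choice of $\xi$. For the glide $\bar z+\alpha$ the points $x,y$ are real and $\varepsilon_v(x,y)=\sgn(x-y)$. In general one may think of $\varepsilon_v(x,y)=1$ as `$x$ lies to the right of $y$'.

\begin{lemma}\label{lem:eps}
Let $v$ be odd and let $x\neq y$ be fixed points of $F_v$. Then
\begin{enumerate}
\item $\varepsilon_v(y,x)=-\varepsilon_v(x,y)$;
\item $\varepsilon_v(F_w(x),F_w(y))=\varepsilon_v(x,y)$ for every $w\in\Z^2$;
\item $\varepsilon_v(x,x-k)=\sgn k$ for every integer $k\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is \eqref{eq:shift} with $i=1$. The map $\widehat F_w$ commutes with $\widehat F_v$ and conjugates $J^2$ to $J^{\pm2}$. So replacing $\xi$ by $\widehat F_w(\xi)$ replaces $c$ by $\pm c$, which gives (2). For $k>0$, statement (3) follows from Lemma~\ref{lem:lift}(1), and for $k<0$ it then follows from (1).
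\end{proof}

\subsection{The intermediate value property}

A continuous map of the line without fixed points moves all points in the same direction. Here is the counterpart of this fact for glides.

\begin{lemma}\label{lem:ivt}
For every $w\in\Z^2\setminus\Sigma$ there is $s(w)\in\{-1,1\}$ such that
\[
\varepsilon_v(x,F_w(x))=s(w)\qquad\text{for all odd $v$ and all $x\in\Fix(F_v)$.}
\]
\end{lemma}

\begin{proof}
Since $F_w$ has no fixed point, $z\mapsto(z,F_w(z))$ maps $\CC$ into $C$. Let $\gamma:\CC\to\widetilde C$ be a lift of this map. For each $v$ the maps $\widehat F_v\circ\gamma$ and $\gamma\circ F_v$ are both lifts of $z\mapsto(F_v(z),F_{v+w}(z))$. Hence there is an integer $c(v)$ with
\begin{equation}\label{eq:cocycle}
\widehat F_v\circ\gamma=J^{2c(v)}\circ\gamma\circ F_v .
\end{equation}
If $u$ and $v$ are odd, then by Lemma~\ref{lem:lift}(2)
\[
\widehat F_u\circ\widehat F_v\circ\gamma=J^{-2c(v)}\circ\widehat F_u\circ\gamma\circ F_v=J^{2c(u)-2c(v)}\circ\gamma\circ F_{u+v}.
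\]
The left-hand side is symmetric in $u$ and $v$, so $c(u)-c(v)=c(v)-c(u)$. Thus $c(v)$ has the same value $c$ for all odd $v$. Evaluating \eqref{eq:cocycle} at $x\in\Fix(F_v)$ gives the assertion with $s(w)=(-1)^c$.
\end{proof}

The following consequence is all that we shall use.

\begin{theorem}[Sign rule]\label{th:rule}
Let $v\in\Sigma$ be odd and let $w,w'\in\Z^2\setminus\Sigma$.
\begin{enumerate}
\item If $w-w'\in\Z v$, then $s(w)=s(w')$.
\item If $w+w'\in\Z v$, then $s(w)=-s(w')$.
\item $s(k,0)=\sgn k$ for every integer $k\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $x\in\Fix(F_v)$. In case (1) we have $F_w(x)=F_{w'}(x)$, and Lemma~\ref{lem:ivt} applies. In case (2) we have $F_w(F_{w'}(x))=x$, so by Lemma~\ref{lem:eps}
\[
s(w')=\varepsilon_v(x,F_{w'}(x))=\varepsilon_v(F_w(x),x)=-s(w).
\]
Statement (3) is Lemma~\ref{lem:eps}(3).
\end{proof}

\section{Unrolling around a 2-periodic orbit}\label{sec:unroll}

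Let $f$ be an orientation-reversing homeomorphism of $S^2$ with a $2$-periodic orbit $\{y,y'\}$, and let $A=S^2\setminus\{y,y'\}$. Take a M\"obius map $\zeta$ with $\zeta(y)=0$ and $\zeta(y')=\infty$. Then
\[
\Pi:\CC\to A,\qquad \Pi(z)=\zeta^{-1}(e^{2\pi iz}),
\]
is a universal covering whose deck transformations are the integer translations.

The map $f$ sends a small positively oriented loop around $y$ to a negatively oriented loop around $y'$, and these two loops are freely homotopic in $A$. So $f$ acts trivially on $\pi_1(A)$, and every lift $F$ of $f|_A$ is a glide. We call $F$ a \emph{glide of $f$}. A point $\Pi(z)$ is fixed by $f^m$ if and only if $z$ is fixed by $F_{(k,m)}$ for some $k$.

Bonino \cite{Bo2} showed that an orbit of period at least $3$ is linked, in an isotopy sense, with a $2$-periodic orbit. We need linking which is detected by a winding number. For odd periods it follows from Theorem~\ref{th:lecalvez}.

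\begin{lemma}\label{lem:link}
Let $f$ be an orientation-reversing homeomorphism of the plane, extended by $f(\infty)=\infty$. If $f$ has an $n$-periodic point with $n\geq3$ odd, then there is a glide of $f$ for which $(0,1)\in\Sigma$ and $(a,n)\in\Sigma$ for some $a\neq0$.
\end{lemma}

\begin{proof}
Let $x$ be $n$-periodic for $f$. As $n$ is odd, $x$ is also $n$-periodic for $g=f^2$. Fix an isotopy $(g_t)$ as in Section~\ref{sec:tools}, take $y\in\CC$ given by Theorem~\ref{th:lecalvez}, and put $y'=f(y)\in\Fix(g)$.

The family $f\circ g_t\circ f^{-1}$ is another isotopy from the identity to $g$. Under it the pair $(f(x),y')$ traces the image by $f\times f$ of the loop $(g_t(x),g_t(y))$. Hence $\ell(f(x),y')\equiv-\ell(x,y)\pmod n$. Moreover $f(x)=g^{(n+1)/2}(x)$, so $\ell(f(x),y')=\ell(x,y')$. Since $n$ is odd, we obtain
\begin{equation}\label{eq:link}
\ell(x,y)-\ell(x,y')\equiv2\ell(x,y)\not\equiv0\pmod n .
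\end{equation}
In particular $y'\neq y$, so $\{y,y'\}$ is a $2$-periodic orbit of $f$.

Take $\zeta(z)=(z-y)/(z-y')$. Then $\Pi(0)=\infty$, so we can choose the lift $F$ with $F(0)=0$. Thus $(0,1)\in\Sigma$. For $\tilde x\in\Pi^{-1}(x)$ we have $F^n(\tilde x)=\tilde x+a$ with $a\in\Z$, and it remains to show that $a\neq0$. The formula
\[
\zeta_t(z)=\frac{g_t(z)-g_t(y)}{g_t(z)-g_t(y')},\qquad\zeta_t(\infty)=1,\qquad 0\leq t\leq n,
\]
defines a homotopy of maps $A\to\CC\setminus\{0\}$ from $\zeta$ to $\zeta\circ f^{2n}$. Let $\Phi_t:\CC\to\CC$ be the homotopy with $\Phi_0=\mathrm{id}$ and $e^{2\pi i\Phi_t}=\zeta_t\circ\Pi$. We have $\Phi_t(0)=0$ for all $t$. So $\Phi_n$ is the lift of $f^{2n}$ which fixes $0$, that is, $\Phi_n=F^{2n}$. Therefore $2a=\Phi_n(\tilde x)-\Phi_0(\tilde x)$ is the winding number of $t\mapsto\zeta_t(x)$ about $0$. This number equals $\ell(x,y)-\ell(x,y')$, which is non-zero by \eqref{eq:link}.
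\end{proof}

\section{The main theorem}\label{sec:main}

\subsection{The plane}

\begin{theorem}\label{th:glide}
Let $F$ be a glide such that $(0,1)\in\Sigma$ and $(a,n)\in\Sigma$, where $a\neq0$ and $n\in\N$ is odd. Then for every $m>n$ we have $(1,m)\in\Sigma$ or $(-1,m)\in\Sigma$.
\end{theorem}

\begin{proof}
We may choose $(a,n)$ with $n$ as small as possible (the value $n=1$ is allowed). Replacing $F$ by the glide $-F(-z)$ changes the sign of the first coordinate of every element of $\Sigma$, so we may also assume that $a>0$. By the minimality of $n$ and the symmetry $\Sigma=-\Sigma$,
\begin{equation}\label{eq:absent}
(k,j)\notin\Sigma\quad\text{if $k\neq0$ and either $j=0$, or $j$ is odd and $|j|<n$.}
\end{equation}

We apply the sign rule twice. If $(k,j)\notin\Sigma$, then $k\neq0$, and Theorem~\ref{th:rule}(1),(3) with $v=(0,1)$ gives $s(k,j)=s(k,0)=\sgn k$. Now Theorem~\ref{th:rule}(2) with $v=(a,n)$ yields the following alternative.
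\begin{itemize}
\item[$(*)$] If $w,w'\in\Z^2$ have positive first coordinates and $w+w'$ is an integer multiple of $(a,n)$, then $w\in\Sigma$ or $w'\in\Sigma$.
\end{itemize}
Fix $m>n$.

\emph{Case 1: $m$ is odd.} If $n$ divides $m$, put $r=m/n$. Otherwise let $r$ be the even integer with $|rn-m|<n$, so that $rn-m$ is odd. In both cases $r\geq2$, and hence $ra-1>0$. In the sum
\[
(1,m)+(ra-1,\,rn-m)=r\,(a,n)
\]
the second term is not in $\Sigma$, by \eqref{eq:absent}. So $(1,m)\in\Sigma$ by $(*)$.

\emph{Case 2: $m$ is even.} We have $am-n>0$ and
\[
(n,nm)+(am-n,\,0)=m\,(a,n).
\]
Again the second term is not in $\Sigma$, so $n\,(1,m)\in\Sigma$. This means that $F_{(1,m)}$ has a periodic point. Since $F_{(1,m)}$ preserves orientation, Theorem~\ref{th:brouwer} gives $(1,m)\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $F$ be the glide from Lemma~\ref{lem:link} and let $m>n$. By Theorem~\ref{th:glide} there is $z$ with $F^m(z)=z\pm1$. The point $\Pi(z)$ is periodic for $f$, and its period $d$ divides $m$. Writing $F^d(z)=z+k$ with $k\in\Z$, we get $k\cdot m/d=\pm1$. Hence $d=m$. Since $m>1$, the point $\Pi(z)$ is not $\infty$, so it lies in the plane.
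\end{proof}

\subsection{The sphere}

Denote by $\Sigma^+$ the set of odd elements of $\Sigma$ with positive height.

\begin{theorem}\label{th:sum}
Let $F$ be a glide such that $\Sigma^+$ has only finitely many elements of each height. If $v_1,v_2,v_3\in\Sigma^+$, then $v_1+v_2+v_3\in\Sigma^+$.
\end{theorem}

\begin{proof}
\emph{Step 1.} We show that $\Sigma$ contains every vector of the form
\begin{equation}\label{eq:repr}
w=u+2rv,\qquad u,v\in\Sigma^+,\quad r\in\N .
\end{equation}
Suppose that such a vector $w$ is not in $\Sigma$. In each representation \eqref{eq:repr} of $w$ we have $0<h(u)<h(w)$, so only finitely many $u$ occur. Choose a representation in which $|\det(u,w)|$ is largest, and consider the odd vector
\[
u'=u-2rv=2u-w .
\]
We have $w-u'\in\Z v$ and $w+u'\in\Z u$. If $u'$ were not in $\Sigma$, the sign rule would give both $s(w)=s(u')$ and $s(w)=-s(u')$. Hence $u'\in\Sigma$, and one of $u'$, $-u'$ lies in $\Sigma^+$. Accordingly, one of
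\[
w=u'+4rv,\qquad w=(-u')+2u
\]
is another representation of the form \eqref{eq:repr}. But $\det(u',w)=2\det(u,w)$, so maximality forces $\det(u,w)=0$.

Thus $u=d\,w_0$ and $w=d'w_0$ for some $w_0\in\Z^2$ and integers $0<d<d'$. Since $u$ is odd, both $d$ and $w_0$ are odd. So $F_{w_0}$ is an orientation-reversing homeomorphism of the plane with a periodic point whose period divides $d$. Either this is a fixed point, or Theorem~\ref{th:main} provides a $d'$-periodic point of $F_{w_0}$. In both cases $w\in\Sigma$, a contradiction.

\emph{Step 2.} Suppose that $w=v_1+v_2+v_3\notin\Sigma$. We may assume that $v_3$ has the smallest height of the three. Put
\[
w'=v_1+v_2-v_3,\qquad w''=v_1-v_2-v_3 .
\]
Both vectors are odd and $h(w')>0$. Since $w=w'+2v_3$, Step 1 shows that $w'\notin\Sigma$. Since $w'=w''+2v_2$ and $w=(-w'')+2v_1$, it also shows that neither $w''$ nor $-w''$ is in $\Sigma^+$. So $w''\notin\Sigma$. Now Theorem~\ref{th:rule}(1) gives $s(w)=s(w')=s(w'')$. On the other hand $w+w''=2v_1$, so Theorem~\ref{th:rule}(2) gives $s(w)=-s(w'')$, a contradiction.
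\end{proof}

\begin{proof}[Proof of statements (1) and (2) of Theorem~\ref{th:sphere}]
Statement (1) is trivial if $f$ has a fixed point. Otherwise $f$ has a period greater than $2$, hence a $2$-periodic orbit by Theorem~\ref{th:bonino}. Let $F$ be a corresponding glide. For odd $m$ the set $\Fix(f^m)$ is a compact subset of the annulus $A$. On it $\Pi(z)\mapsto F^m(z)-z$ is a well-defined continuous function with integer values, so it takes finitely many values. Therefore Theorem~\ref{th:sum} applies. By assumption $\Sigma^+$ has elements of heights $p$, $q$ and $r$. Their sum gives a fixed point of $f^{p+q+r}$.

In (2), the prime $m=ip+jq$ is at least $4$, so it is odd, and so is $i+j$. Applying (1) repeatedly, we find a fixed point of $f^m$. Its period is $m$ or $1$. In the latter case we remove this point from the sphere and apply Theorem~\ref{th:main} with $n=\max(p,q)<m$.
\end{proof}

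\begin{remark}
If $f$ has no fixed point and $ip+jq$ is composite, our argument does not control the least period of the orbit obtained. We do not know whether every number $ip+jq$ with $i,j\in\N$ must be a period in that case.
\end{remark}

\section{Model maps}\label{sec:models}

We turn circle maps into sphere homeomorphisms by the inverse limit method of Barge and Martin \cite{BM}. It rests on the following theorem of Brown \cite{Bn}: if a map $\psi$ of a compact metric space $X$ is a uniform limit of homeomorphisms of $X$, then the inverse limit
\[
X_\psi=\{(z_0,z_1,\dots):\ z_i\in X,\ \psi(z_{i+1})=z_i\text{ for all }i\}
\]
is homeomorphic to $X$.

\begin{lemma}\label{lem:model}
Let $\varphi:\R/\Z\to\R$ be continuous, let $g(x)=x+\varphi(x)$ be the corresponding map of the circle $\R/\Z$, and let $K\subset\N$. There is an orientation-reversing homeomorphism $f$ of the sphere which has as many fixed points as $g$ and satisfies
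\[
\Per(f)=\Per(g)\cup\{2\}\cup\{2k:k\in K\}.
\]
\end{lemma}

\begin{proof}
Regard the sphere $X$ as the cylinder $\R/\Z\times\R$ with two poles added. Fix $M>\max|\varphi|$ and choose three continuous functions $\R\to\R$ as follows.
\begin{itemize}
\item $\chi(y)=\max(0,1-|y|/M)$.
\item $\tau(y)=y$ for $|y|\leq M$, while $\tau(M+k)=1/k$ and $\tau(-M-k)=0$ for all $k\in\N$.
\item $\rho$ is odd, vanishes on $[0,M]$, is affine on $[M,M+1]$, and
\[
\rho(y)=y-\tfrac12\min\bigl(1,\dist(y,M+K)\bigr)\quad\text{for }y\geq M+1,
\]
where the distance to the empty set is $\infty$.
\end{itemize}
The function $\rho$ is non-decreasing and onto. We have $|\rho(y)|\leq|y|$, with equality exactly when $y=0$ or $|y|\in M+K$. Define
\[
V(x,y)=(x,\,y+\chi(y)\varphi(x)),\qquad W(x,y)=(x+\tau(y),\,-y),\qquad R(x,y)=(x,\rho(y)).
\]
These maps extend to $X$. The map $V$ is an orientation-preserving homeomorphism which is the identity for $|y|\geq M$, and $W$ is an orientation-reversing homeomorphism which exchanges the poles. Put $\psi=R\circ W\circ V$. Replacing $\rho(y)$ by $\rho(y)+\eta\arctan y$ and letting $\eta\downarrow0$, we see that $\psi$ is a uniform limit of orientation-reversing homeomorphisms.

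The map $\psi$ sends the band $|y|\leq M$ into the circle $y=0$, and $\psi(x,0)=(g(x),0)$. For $|y|>M$ it is given by $\psi(x,y)=(x+\tau(y),-\rho(y))$. So $|y|$ does not increase along orbits, and it is constant along periodic ones. Hence a periodic orbit other than the pair of poles lies either in $\{y=0\}$, or in $\{|y|=M+k\}$ for some $k\in K$. The latter set consists of two circles exchanged by $\psi$, on which $\psi^2$ is the rotation by $1/k$. All its points are therefore $2k$-periodic. Thus $\psi$ has the required periods and fixed points.

By Brown's theorem $X_\psi$ is a sphere. The shift $f(z_0,z_1,\dots)=(\psi(z_0),z_0,z_1,\dots)$ is a homeomorphism of $X_\psi$. The projection onto $z_0$ semiconjugates $f$ to $\psi$ and gives a period-preserving bijection between their periodic points. Since $\psi$ has degree $-1$, the continuity of \v{C}ech cohomology shows that this projection induces an isomorphism on $H^2$. Hence $f$ also has degree $-1$.
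\end{proof}

Note that the sum of $\varphi$ over any periodic orbit of $g$ is an integer.

\begin{proof}[Proof of Theorem~\ref{th:class}]
Conditions (1) and (2) are necessary by Theorems~\ref{th:bonino} and~\ref{th:main}. Conversely, let $E$ satisfy them. The sets $\varnothing$ and $\{1\}$ are realized by $\bar z+1$ and $\bar z/2$. In all other cases $2\in E$. Put $K=\{k\in\N:2k\in E\}$.

We choose $\varphi$ with $0\leq\varphi<1$ which has exactly one zero if $1\notin E$, and exactly two zeros if $1\in E$. These zeros are the fixed points of $g$. We impose one more requirement, depending on $E$.
\begin{itemize}
\item If $E$ contains no odd number greater than $1$, we take $\varphi$ with Lipschitz constant less than $1$. Then $g$ is an orientation-preserving circle homeomorphism with a fixed point, so $\Per(g)=\{1\}$.
\item Otherwise let $n$ be the least odd element of $E\setminus\{1\}$. We take $\varphi\leq1/n$, with equality at all points $j/n$. Then $0$ is $n$-periodic. The sum of $\varphi$ over an orbit of period less than $n$ is an integer in $[0,1)$, so $\varphi$ vanishes on this orbit, and the orbit is a fixed point. Hence $\{1,n\}\subset\Per(g)\subset\{1\}\cup\{m:m\geq n\}$.
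\end{itemize}
Take $f$ from Lemma~\ref{lem:model} and remove one of its fixed points from the sphere. We obtain an orientation-reversing homeomorphism of the plane whose periods all lie in $E$. It has a fixed point if $1\in E$, and it has every even element of $E$ as a period. In the second case it has period $n$, and so all periods $m>n$ by Theorem~\ref{th:main}. Its set of periods is therefore $E$.
\end{proof}

\begin{proof}[Proof of the converse in Theorem~\ref{th:sphere}]
Choose integers $a,b$ with $bp-aq=1$. Since $p$ is odd, the sets $P=\frac1p\Z$ and $Q=\frac1{2q}+\frac1q\Z$ are disjoint. Take $\varphi$ with $a/p\leq\varphi\leq b/q$, equal to $a/p$ on $P$ and to $b/q$ on $Q$. Then $p,q\in\Per(g)$.

Consider any $m$-periodic orbit of $g$, and let $k\in\Z$ be the sum of $\varphi$ over it. The integers $i=bm-qk$ and $j=pk-am$ are non-negative, and $m=ip+jq$. If $j=0$, then $\varphi=a/p$ on the whole orbit, so $m=p$. In the same way $i=0$ gives $m=q$. Now apply Lemma~\ref{lem:model} with $K=\varnothing$.
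\end{proof}

\section{Examples of application}\label{sec:app}

\subsection{Embeddings of the disc}

A map is often given only on a trapping region, as in \cite{GZ}. Theorem~\ref{th:main} carries over to that setting.

\begin{theorem}\label{th:disc}
Let $D$ be a closed two-dimensional disc and let $f:D\to D$ be continuous, injective and orientation-reversing. If $f$ has an $n$-periodic point with $n\geq3$ odd, then $f$ has periods $1$, $2$ and all $m>n$.
\end{theorem}

\begin{proof}
We may take $D=\{|z|\leq1\}$. By the Schoenflies theorem $f$ extends to a homeomorphism of the plane, still denoted by $f$. The function $\mu(t)=\max_{|z|\leq t}|f(z)|$ is continuous, strictly increasing and unbounded, and $\mu(1)\leq1$. Define a homeomorphism $\lambda$ of $[0,\infty)$ by
\[
\lambda(t)=t\quad\text{for }t\leq1,\qquad \lambda(t)=\min\Bigl(t,\ \mu^{-1}\bigl(\tfrac{1+t}2\bigr)\Bigr)\quad\text{for }t\geq1 .
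\]
Then $f_1(te^{i\alpha})=f(\lambda(t)e^{i\alpha})$ is an orientation-reversing homeomorphism of the plane. It agrees with $f$ on $D$ and satisfies $|f_1(z)|\leq(1+|z|)/2<|z|$ outside $D$. So all periodic points of $f_1$ lie in $D$. Theorems~\ref{th:main} and~\ref{th:bonino} give the periods $m>n$ and $2$, and Brouwer's fixed point theorem gives period $1$.
\end{proof}

\begin{remark}
Theorem~\ref{th:disc} needs no contracting grid, and the given orbit may have any stability type. On the other hand, it does not contain the theorem of \cite{GZ}. That theorem holds in all dimensions, and it applies to the Poincar\'e maps of the R\"ossler system, which preserve orientation.
\end{remark}

\subsection{H\'enon and Lozi maps}

For any continuous $\phi:\R\to\R$ and any $b>0$, the map
\[
H(x,y)=(\phi(x)+y,\ bx)
\]
is an orientation-reversing homeomorphism of the plane. The choices $\phi(x)=1-ax^2$ and $\phi(x)=1-a|x|$ give the H\'enon and Lozi maps. From Theorem~\ref{th:main} we get the following statement, in which $b$ need not be small.

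\begin{theorem}
For every continuous $\phi$ and every $b>0$, if $H$ has an orbit of odd period $n\geq3$, then it has orbits of all periods $m>n$.
\end{theorem}

For example, Szymczak \cite{Sz} used a computer-assisted Conley index argument to show that the H\'enon map with $a=1.4$, $b=0.3$ has orbits of all periods other than $3$ and $5$. The periods $m>7$ now follow from the existence of a single $7$-periodic orbit.

\subsection{Periodic equations with a symmetry}

Orientation-reversing maps also arise from differential equations with symmetries, as in \cite{RS}. Consider a planar equation $z'=Y(t,z)$, where $Y$ is continuous and solutions are unique and defined for all time. Suppose that $Y(t+1,\bar z)=\overline{Y(t,z)}$. If $z(t)$ is a solution, then so is $\overline{z(t+1)}$. The map $f:z(0)\mapsto\overline{z(1)}$ is an orientation-reversing homeomorphism, and $f^2$ is the time-$2$ map.

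For odd $n$, the $n$-periodic points of $f$ correspond to the symmetric subharmonics of order $n$. These are the solutions with $z(t+n)=\overline{z(t)}$ whose initial value is $n$-periodic for the time-$2$ map. By Theorem~\ref{th:main}, one symmetric subharmonic of odd order $n\geq3$ forces symmetric subharmonics of all odd orders $m>n$.

\end{document}
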